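\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\lat}{\mathfrak{l}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title{Tight frames of exponentials and translative packings of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a convex body $K\subset\R^d$, let $\rr(K)$ be the least density of a weighted tight frame of exponentials for $L^2(K)$, divided by $|K|$, and let $\ttt(K)$ be the reciprocal of the translative packing density of $K$. By the Fuglede theorem for convex bodies, $\rr(K)=1$ if and only if $\ttt(K)=1$. The quantitative Fuglede problem asks whether $\rr(K)-1$ and $\ttt(K)-1$ are comparable in each fixed dimension. We show that the answer is negative in both directions. For every $d\ge6$, there are symmetric polytopes $K_\eps$ with $\ttt(K_\eps)-1=O(\eps^3)$ and $\rr(K_\eps)-1\ge c\,\eps^2$. For every $d\ge17$, there are polytopes for which the two roles are reversed. It follows also that, in every dimension $d\ge 6$, some symmetric convex polytope has a translative packing denser than all of its lattice packings.
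\end{abstract}

\noindent\textbf{\textit{Keywords:}} Tight frame, Beurling density, Fuglede's conjecture, packing, weak tiling.

\noindent\textbf{\textit{2020 Mathematics Subject Classification:}} Primary 42C15; Secondary 52C17, 52C22.

\section{Introduction}

Let $K\subset\R^d$ be a convex body with Lebesgue measure $|K|$. We write $e(x)=e^{2\pi i x}$ and $\hat f(\xi)=\int f(x)\,e(-\xi\cdot x)\,dx$. Consider a measure $\sigma=\sum_{\lambda\in\Lambda}w_\lambda\,\delta_\lambda$, where $\Lambda\subset\R^d$ is locally finite and $w_\lambda>0$. We call $\sigma$ a {\it tight measure} for $K$ if
\begin{equation}\label{tight}
\int_{\R^d}|\hat f(\xi)|^2\,d\sigma(\xi)=\|f\|_2^2,\quad f\in L^2(K),
\end{equation}
that is, if the functions $\sqrt{w_\lambda}\,e(\lambda\cdot x)$ form a Parseval frame for $L^2(K)$. The number of frequencies used is measured by the lower Beurling density
$$
\mathcal{D}^-(\Lambda)=\liminf_{R\to\infty}\,\inf_{x\in\R^d}\frac{\#\left(\Lambda\cap(x+[0,R)^d)\right)}{R^d}.
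$$
Following X.~Huang \cite{H2}, we let $\rr(K)$ be the infimum of $\mathcal{D}^-(\Lambda)/|K|$ over all tight measures for $K$. We let $1/\ttt(K)$ be the supremum of the densities of packings by translates of $K$, and $1/\lat(K)$ the same supremum for lattice packings. The dual of a packing lattice carries a tight measure, so
\begin{equation}\label{chain}
1\le\rr(K)\le\lat(K)\quad\text{and}\quad 1\le\ttt(K)\le\lat(K).
\end{equation}

Fuglede \cite{Fu} conjectured that a set has an orthogonal basis of exponentials exactly when it tiles by translations. Both implications fail for general sets, as shown by Tao \cite{Ta} and by Kolountzakis and Matolcsi \cite{KM}. Convex bodies behave much better. A convex tile is a lattice tile by the Venkov--McMullen theorem \cite{Mc}, and Lev and Matolcsi \cite{LM} proved Fuglede's conjecture for convex bodies in all dimensions (see also \cite{KLM}). Since $\rr(K)=1$ precisely when there is an orthogonal basis of exponentials (\cite{H1}), their theorem can be written as
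$$
\rr(K)=1\iff\ttt(K)=1.
$$
Huang showed that, in a fixed dimension, the {\it excesses} $\rr(K)-1$ and $\ttt(K)-1$ tend to zero together (\cite[Proposition 14.1]{H2}). He also showed that, for the union of two intervals of equal length, they differ by a factor of at most two (\cite[Proposition 10.1]{H2}). He then posed the {\it quantitative Fuglede problem} (\cite[Section 1.4]{H2}): are there constants $0<c_d\le C_d<\infty$ such that
\begin{equation}\label{problem}
c_d\,(\ttt(K)-1)\le\rr(K)-1\le C_d\,(\ttt(K)-1)
\end{equation}
for all convex bodies $K\subset\R^d$? Our main result shows that each of these two inequalities is false.

\begin{theorem}\label{main}
\begin{enumerate}[(a)]
\item For every $d\ge6$, there are centrally symmetric convex polytopes $K_\eps\subset\R^d$ and constants $c,C>0$ such that, for all small $\eps>0$,
$$
\ttt(K_\eps)-1\le C\eps^3\quad\text{and}\quad\rr(K_\eps)-1\ge c\,\eps^2.
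$$
The first bound is given by a packing whose set of translations consists of two cosets of a lattice.
\item For every $d\ge17$, there are centrally symmetric convex polytopes $K_\eps\subset\R^d$ and constants $c,C>0$ such that, for all small $\eps>0$,
$$
\rr(K_\eps)-1\le C\eps^3\quad\text{and}\quad\ttt(K_\eps)-1\ge c\,\eps^2.
$$
The first bound is given by a periodic tight measure with all weights equal to $1$.
\end{enumerate}
\end{theorem}

In higher dimensions, $\eps^3$ can be replaced by an arbitrarily large power of $\eps$ (Remark \ref{powers}). The right-hand inequality in (\ref{problem}) does hold in the plane, where $\ttt=\lat$ by a theorem of Rogers \cite{Ro}. We do not decide the remaining low-dimensional cases.

Whether the identity $\ttt=\lat$ extends to convex bodies in higher dimensions is a classical question in the theory of packings (see \cite[Chapter 1]{BMP} for background). Part (a) and (\ref{chain}) have the following immediate consequence. We are not aware of an earlier example of this kind.

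\begin{corollary}
For every $d\ge6$, there is a centrally symmetric convex polytope in $\R^d$ whose translative packing density is strictly larger than its lattice packing density.
\end{corollary}

The polytopes are perturbations of a prism over a lattice tile which has some very small facets. The prism tiles space by columns that can slide vertically. By bending the small facets, we forbid a prescribed interval of relative heights for each pair of columns meeting along such a facet. This preserves convexity and changes the volume by $O(\eps^3)$. On the other hand, avoiding these constraints by moving the columns sideways costs at least a multiple of $\eps^2$. The constraints mean different things for packings and for tight measures, and we choose them so that only one of the two can comply.

The lower bounds use weak tilings, a notion introduced by Lev and Matolcsi \cite{LM}, and the positive-definite measures behind the linear programming bounds in \cite{KLM,H1}. The layered frequency sets that appear are the usual ones for cylinders (see \cite{GrL}). The constraints in part (b) come from Tao's counterexample \cite{Ta}, in the group $(\Z/3\Z)^4$ (compare \cite{Ma}).

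In Section 2, we attach positive-definite measures to packings and to tight measures. The polytopes are constructed in Section 3. Section 4 contains the rigidity estimate responsible for the term $\eps^2$, and Theorem \ref{main} is proved in Section 5.

\section{Autocorrelations of packings and tight measures}

We write $\tilde f(x)=\overline{f(-x)}$ and $\delta_X=\sum_{x\in X}\delta_x$. A positive measure $\mu$ is {\it translation-bounded} if $\sup_x\mu(x+[0,1]^d)<\infty$. Limits of measures are weak-$*$ limits, tested against $C_c(\R^d)$.

We call $\gamma$ {\it doubly positive} if it is an even, positive, tempered measure and $\hat\gamma$ is also a positive measure. By mollification, we then have
\begin{equation}\label{parseval}
\int f*\tilde g\,d\gamma=\int\hat f\;\overline{\hat g}\,d\hat\gamma
\end{equation}
for compactly supported $f,g\in L^2$. In particular, $f*\tilde f*\gamma$ is a continuous positive-definite function, and is thus bounded by its value at $0$. Hence $\gamma$ is translation-bounded, with a bound controlled by the mass of a fixed neighborhood of the origin.

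We recall some standard facts from diffraction theory (see \cite{Ho}). Let $\mu$ be positive and translation-bounded, and let $Q_n$ be cubes whose side lengths tend to infinity. After passing to a subsequence, the {\it mean} and the {\it autocorrelation}
$$
m=\lim_{n\to\infty}\frac{\mu(Q_n)}{|Q_n|},\qquad
\alpha=\lim_{n\to\infty}\frac{(\mu|_{Q_n})*(\mu|_{Q_n})^{\sim}}{|Q_n|}
$$
exist. The measure $\alpha$ is doubly positive, with a translation bound depending only on that of $\mu$. For Schwartz functions $\phi$ and $\psi$, the averages of $\mu*\phi$ over $Q_n$ tend to $m\,\hat\phi(0)$, and
\begin{equation}\label{mean}
\lim_{n\to\infty}\frac1{|Q_n|}\int_{Q_n}(\mu*\phi)\,\overline{(\mu*\psi)}\,dx
=\int\phi*\tilde\psi\,d\alpha=\int\hat\phi\;\overline{\hat\psi}\,d\hat\alpha.
\end{equation}
The Cauchy--Schwarz inequality then gives $\hat\alpha(\{0\})\ge m^2$.

\begin{lemma}\label{auto}
Let $K=-K$ be a convex body.
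\begin{enumerate}[(a)]
\item Suppose that $K+X$ is a packing and that $\delta_X$ has mean $m>0$ and autocorrelation $\alpha$. Then $\gamma=\alpha/m$ equals $\delta_0$ on $\inte(2K)$, and $\hat\gamma(\{0\})\ge m$.
\item Let $\sigma$ be a tight measure for $K$ with support $\Lambda$. Then $\sigma$ is translation-bounded, with a bound depending only on the inradius of $K$. Along suitable cubes, it has mean $1$ and an autocorrelation $\alpha$ such that $\gamma=\hat\alpha$ equals $\delta_0$ on $\inte(2K)$ and $\hat\gamma(\{0\})\ge1/\mathcal{D}^-(\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $(X-X)\cap\inte(2K)=\{0\}$.

For (b), let $f\in C_c^\infty(\inte K)$ be real. Applying (\ref{tight}) to the modulations of $f$, we get $\sigma*|\hat f|^2=\|f\|_2^2$, which gives the translation bound. If a measure satisfies the frame inequalities for $L^2$ of a cube, its lower and upper Beurling densities lie between the frame bounds (Gabardo and Lai \cite[Theorem 1]{GaL}). Hence $\sigma$ has mean $1$ along every sequence of growing cubes. Choose the cubes so that $\#(\Lambda\cap Q_n)/|Q_n|\to\mathcal{D}^-(\Lambda)$. By the Cauchy--Schwarz inequality,
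$$
\hat\gamma(\{0\})=\alpha(\{0\})\ge\limsup_{n\to\infty}\frac1{|Q_n|}\sum_{\lambda\in\Lambda\cap Q_n}w_\lambda^2\ge\frac1{\mathcal{D}^-(\Lambda)}.
$$
Furthermore,
$$
\int f*\tilde f\,d\gamma=\int|\hat f|^2\,d\alpha=\lim_{n\to\infty}\frac1{|Q_n|}\int_{Q_n}\sigma*|\hat f|^2\,d\sigma=\|f\|_2^2.
$$
Shrinking the support of $f$, with $\|f\|_2=1$, we obtain $\gamma(\{0\})=1$. Given $x\in\inte(2K)$, we then take $f\ge0$ with $f(\pm x/2)>0$ and conclude that $\gamma-\delta_0$ vanishes near $x$.
\end{proof}

The next lemma turns information about a limit of autocorrelations into information about a single measure.

\begin{lemma}\label{select}
Let $\mu_j$ be positive measures with a common translation bound, with means $m_j\to1$ and autocorrelations $\alpha_j\to\alpha$. Then $\hat\alpha\ge\delta_0$, and there is a positive translation-bounded measure $\mu$ such that
\begin{enumerate}[(i)]
\item $\supp\mu-\supp\mu\subset\supp\alpha$;
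\item $\mu*\phi=\hat\phi(0)$ identically, for every Schwartz function $\phi$ with $\int|\hat\phi|^2\,d(\hat\alpha-\delta_0)=0$.
\end{enumerate}
In particular, $\hat\mu=\delta_0$ outside $\supp(\hat\alpha-\delta_0)$.
\end{lemma}

\begin{proof}
The common bound implies that $\hat\alpha_j\to\hat\alpha$ as tempered distributions, so $\hat\alpha(\{0\})\ge\lim m_j^2=1$. If $\phi$ is as in (ii), then, by (\ref{mean}), the function $|\mu_j*\phi-\hat\phi(0)|^2$ has mean value
$$
\int|\hat\phi|^2\,d\hat\alpha_j+(1-2m_j)\,|\hat\phi(0)|^2,
$$
and this tends to $0$ as $j\to\infty$. Next, let $U,U'$ be rational open balls such that $\overline U-\overline{U'}$ misses $\supp\alpha$. Let $\phi_U,\phi_{U'}\ge0$ be smooth and positive exactly on $-U$ and $-U'$, respectively. The mean value of $(\mu_j*\phi_U)(\mu_j*\phi_{U'})$ also tends to $0$.

Let $\phi$ range over a countable dense subset of the functions in (ii), and let $U,U'$ range over all the pairs above. This gives countably many sequences of non-negative functions whose mean values tend to $0$. By a diagonal argument, there are points $y_j$ such that each of these sequences, evaluated at $y_j$, tends to $0$. Let $\mu$ be a subsequential limit of the translates $\mu_j(\cdot+y_j)$. Then $\mu(U)\,\mu(U')=0$ for all the pairs above, which is (i). Also $(\mu*\phi)(0)=\hat\phi(0)$ for all $\phi$ as in (ii), by density. This class of functions is translation-invariant, so (ii) follows.
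\end{proof}

\section{Perturbations of a prism with small facets}

Fix $d\ge6$. Let $E=\R^d/\R(1,\dots,1)$, and let $L$ be the image of $\Z^d$ in $E$. A basis of $L$ identifies $E\times\R$ with $\R^d$. This fixes the Lebesgue measure and the Fourier transform. The lattice $L$ has covolume $1$, and we denote its dual by $L^*$.

We place the indices $1,\dots,d$ on a cycle. For $0\le\eps\le1$, put $p_{ij}=1$ if $i$ and $j$ are neighbors on the cycle and $p_{ij}=\eps$ otherwise, and define an inner product on $E$ by
$$
\ip{x}{y}_\eps=\sum_{i<j}p_{ij}\,(x_i-x_j)(y_i-y_j).
$$
With these inner products, $L$ is a lattice of Voronoi's first kind (see \cite{CS}). Norms $|x|$ and open balls $B(x,r)$ in $E$ will always refer to $\ip{\cdot}{\cdot}_0$. If we put $\bar x_i=x_i-x_{i+1}$, with cyclic indices, then $x\mapsto\bar x$ is an isometry of $E$ onto the hyperplane $\sum_i\bar x_i=0$, and it maps $L$ onto the integer points of this hyperplane.

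Let $\T\subset L$ be the set of indicator vectors $1_S$ of the non-empty proper subsets $S\subset\{1,\dots,d\}$. Note that $-1_S=1_{S^c}$ in $E$. For $t=1_S$, let $\kappa(t)$ be the number of maximal arcs of the cycle that make up $S$. Then $\bar t$ has $\kappa(t)$ entries $+1$ and $\kappa(t)$ entries $-1$, and its other entries are $0$. The vectors with $\kappa(t)=1$ will be called {\it roots}. They generate $L$, and they are the vectors $\rho_{ij}$, $i\ne j$, for which $\bar\rho_{ij}$ has $+1$ in place $i$ and $-1$ in place $j$.

\begin{definition}
A {\it pattern} is a family $(C_t)_{t\in\T}$ of open, possibly empty, subintervals of $(-1,1)$ such that $C_{-t}=-C_t$ for all $t$, and $C_t=\emptyset$ if $t$ is a root. We say that $t$ is {\it active} if $C_t\ne\emptyset$.
\end{definition}

Given a pattern, put $h_t(s)=\frac14\min(s-a,\,b-s)$ if $C_t=(a,b)$ is non-empty, and $h_t=0$ otherwise. Each $h_t$ is concave and is positive exactly on $C_t$. Moreover, $|h_t|\le\frac12$ on $[-1,1]$ and $h_{-t}(s)=h_t(-s)$. With $I=[-\frac12,\frac12]$, we define
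\begin{align*}
V_\eps&=\{x\in E:\ 2\ip{x}{t}_\eps\le\ip{t}{t}_\eps\ \text{ for all }t\in\T\},\\
K_\eps&=\{(x,s)\in E\times I:\ 2\ip{x}{t}_\eps\le\ip{t}{t}_\eps+\eps\,h_t(2s)\ \text{ for all }t\in\T\},
\end{align*}
and $P=K_0=V_0\times I$. We define $V_\eps^\pm$ like $V_\eps$, but with $\pm\eps/2$ added to the right-hand side when $t$ is active. All these sets are convex polytopes, symmetric about the origin, and
\begin{equation}\label{sandwich}
V_\eps^-\times I\subset K_\eps\subset V_\eps^+\times I.
\end{equation}
As $\eps\to0$, the polytopes $V_\eps^\pm$ converge to $V_0$.

\begin{lemma}\label{geometry}
Suppose that $\kappa(t)\ge k\ge2$ for every active $t$. Then the following hold for small $\eps$.
\begin{enumerate}[(a)]
\item $V_\eps$ is the Voronoi cell of $L$ for $\ip{\cdot}{\cdot}_\eps$. In particular, it tiles with $L$ and $|V_\eps|=1$. Also,
$V_0=\{x:\ \bar x_i-\bar x_j\le1\text{ for all }i,j\}$.
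\item Both $|V_\eps^-|$ and $|K_\eps|$ are equal to $1+O(\eps^{2k-1})$.
\item If $\eps>0$, $y\in L\setminus\{0\}$ and $(y,s)\in\inte(2K_\eps)$, then $y\in\T$ and $s\in C_y$.
\item If $J\subset C_t$ is compact, there is $c>0$, independent of $\eps>0$, such that $B(t,c\eps)\times J\subset\inte(2K_\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is classical, and we recall the argument. Represent $y\in L\setminus\{0\}$ by an integer vector with smallest entry $0$. Then $y=\sum_n t_n$, where $t_n$ is the indicator of $\{i:y_i\ge n\}$, $1\le n\le\max_iy_i$. These sets are nested, so $\ip{t_n}{t_{n'}}_\eps\ge0$. For $x\in V_\eps$, we thus have $2\ip{x}{y}_\eps\le\sum_n\ip{t_n}{t_n}_\eps\le\ip{y}{y}_\eps$. When $\eps=0$, the inequality for $\rho_{ij}$ reads $\bar x_i-\bar x_j\le1$, and the inequality for any $t\in\T$ is a sum of $\kappa(t)$ of these.

For (b), let $x\in V_\eps^+\setminus V_\eps^-$. The inequalities for the roots show that $x$ is bounded and that $\bar x_i-\bar x_j\le1+O(\eps)$ for all $i,j$. For some active $t$, we also have
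$$
\sum_{i:\,\bar t_i=1}\bar x_i-\sum_{j:\,\bar t_j=-1}\bar x_j\ge\kappa(t)-O(\eps).
$$
The indices in the two sums can be paired in any way we like. Hence $\bar x_i-\bar x_j=1+O(\eps)$ whenever $\bar t_i=1$ and $\bar t_j=-1$. These linear forms span a space of dimension $2\kappa(t)-1$. It follows that $|V_\eps^+\setminus V_\eps^-|=O(\eps^{2k-1})$, and we conclude by (a) and (\ref{sandwich}).

For (c) and (d), note that $\inte(2K_\eps)$ is given by the conditions
\begin{equation}\label{interior}
|s|<1\quad\text{and}\quad\ip{x-t}{t}_\eps<\eps\,h_t(s),\quad t\in\T,
\end{equation}
and that, for $t=1_S$,
\begin{equation}\label{cut}
\ip{y-t}{t}_\eps=\sum_{i\in S,\ j\notin S}p_{ij}\,(y_i-y_j-1).
\end{equation}
If $y\in L$ is not in $\T\cup\{0\}$, take $t=t_1$ from the decomposition above. All the terms in (\ref{cut}) are then non-negative and one is at least $\eps$, so (\ref{interior}) fails. If $y\in\T$, the condition for $t=y$ gives $s\in C_y$. This proves (c).

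If $t,t'\in\T$ are distinct, (\ref{cut}) gives $\ip{t-t'}{t'}_\eps\le-\eps$. At the points of $\{t\}\times J$, each inequality in (\ref{interior}) indexed by $\T$ therefore holds with a margin of at least $\eps\min(\frac12,\min_Jh_t)$. This proves (d).
\end{proof}

\section{Limits of nearly extremal measures}

In this section, we fix a pattern and let $\eps$ tend to $0$ along a sequence. We assume that $\gamma_\eps$ are doubly positive measures on $E\times\R$ such that
\begin{equation}\label{hyp}
\gamma_\eps=\delta_0\ \text{ on }\inte(2K_\eps)\quad\text{and}\quad\hat\gamma_\eps(\{0\})\ge1-o(\eps^2).
\end{equation}
These measures have a common translation bound, so we may assume that $\gamma_\eps\to\gamma$. The limit is doubly positive and equals $\delta_0$ on $\inte(2P)$.

Define measures on $E$ by
$$
\beta_\eps(A)=\int_{A\times\R}(1-|s|)_+\,d\gamma_\eps(x,s),
$$
and define $\beta$ from $\gamma$ in the same way, so that $\beta_\eps\to\beta$. Apply (\ref{parseval}) to functions of the form $f(x)\,1_I(s)$. This shows that $\hat\beta_\eps$ is the image of the measure
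\begin{equation}\label{marginal}
\Big(\frac{\sin\pi z}{\pi z}\Big)^2d\hat\gamma_\eps(\xi,z)
\end{equation}
under the projection $(\xi,z)\mapsto\xi$, and likewise for $\hat\beta$. Thus $\beta_\eps$ and $\beta$ are doubly positive, and $\hat\beta_\eps(\{0\})\ge1-o(\eps^2)$. By (\ref{sandwich}), $\beta_\eps=\delta_0$ on $\inte(2V_\eps^-)$.

The main result of the section requires three lemmas. The first one says that $\beta_\eps$ is nearly a weak tiling.

\begin{lemma}\label{weak}
Let $g_\eps$ be the indicator function of $V_\eps^-$. For every ball $B\subset E$, we have
$\|g_\eps*\beta_\eps-1\|_{L^2(B)}=o(\eps)$.
\end{lemma}

\begin{proof}
Put $v=|V_\eps^-|=1+O(\eps^3)$ and $b=\hat\beta_\eps(\{0\})$. Since $g_\eps*\tilde g_\eps$ vanishes outside $\inte(2V_\eps^-)$, (\ref{parseval}) gives
$$
v=b\,v^2+\int_{\xi\ne0}|\hat g_\eps|^2\,d\hat\beta_\eps.
$$
Hence $bv=1+o(\eps^2)$, and the last integral is $o(\eps^2)$. For $f\in L^2(B)$, we have $\int|\hat f|^2d\hat\beta_\eps=\int f*\tilde f\,d\beta_\eps\le C_B\|f\|_2^2$. By (\ref{parseval}) and the Cauchy--Schwarz inequality,
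$$
\Big|\int(g_\eps*\beta_\eps-bv)\,\overline f\,dx\Big|=\Big|\int_{\xi\ne0}\hat g_\eps\,\overline{\hat f}\,d\hat\beta_\eps\Big|\le o(\eps)\,\|f\|_2,
$$
uniformly in $f$.
\end{proof}

Fix $\chi=f*\tilde f$, where $f\ge0$ is continuous on $E$, $\|f\|_2=1$ and $\supp f\subset B(0,\frac12)$. Then $0\le\chi\le\chi(0)=1$, and $\chi$ is supported in $B(0,1)$. The convolution of a dilate of $\chi$ with a doubly positive measure is a real positive-definite function. We shall use twice the standard inequality
\begin{equation}\label{subadd}
\sqrt{1-\psi(x+y)}\le\sqrt{1-\psi(x)}+\sqrt{1-\psi(y)},
\end{equation}
valid for real positive-definite functions with $\psi(0)=1$.

\begin{lemma}\label{unique}
We have $\beta=\delta_L$.
\end{lemma}

\begin{proof}
Write $V=V_0$ and $\nu=\beta-\delta_0$. By Lemma \ref{weak}, $1_V*\beta=1$ a.e. The function $y\mapsto\nu(y-V)$ is upper semicontinuous, and $y\mapsto\nu(y-\inte V)$ is lower semicontinuous. Therefore
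\begin{equation}\label{semi}
\nu(y-V)\ge1\ \text{ for }y\notin\inte V,\qquad\nu(y-\inte V)\le1\ \text{ for all }y.
\end{equation}
Only differences of barred coordinates matter in what follows, so we specify these coordinates up to an additive constant. Fix $i$, and let $p$ be the vertex of $V$ with $\bar p_i=1$ and $\bar p_l=0$ for $l\ne i$. For $x\in E$, write $w=p-x$. For $j\ne i$, put
$$
A_j=\{x:\ \bar w_j=\bar w_i+1\ \text{ and }\ \bar w_i\le\bar w_l<\bar w_j\ \text{ for all }l\ne i,j\}.
$$
These sets are disjoint.

We first show that $\nu(A_j)\ge1$. Let $\bar\theta_i=\bar\theta_j=0$ and $\bar\theta_l=1$ for $l\ne i,j$. For $0<\tau<1$, the point $y=p+\tau\theta$ lies on the boundary of $V$, and $\bar y_a-\bar y_b=1$ only for $(a,b)=(i,j)$. Let $x\in\supp\nu$ with $y-x\in V$. Since $x\notin\inte(2V)$, we have $\bar x_a-\bar x_b\ge2$ for some pair $(a,b)$. As $x=y-(y-x)$, this pair must be $(i,j)$, and it follows that
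$$
\bar w_j=\bar w_i+1,\qquad\bar w_i\le\bar w_l+\tau\le\bar w_j\quad(l\ne i,j).
$$
A point $x$ for which this holds with arbitrarily small $\tau$ belongs to $A_j$. The first inequality in (\ref{semi}) and the reverse Fatou lemma now give $\nu(A_j)\ge1$.

Next, fix $l\ne i,j$, and let $\bar\theta_l=-2$, $\bar\theta_j=-1$, with the other coordinates equal to $0$. Suppose that $x\in A_l$, or that $x\in A_j$ and $\bar w_l>\bar w_i$. In both cases $w\in V$, and $\bar\theta_a<\bar\theta_b$ whenever $\bar w_a-\bar w_b=1$. Thus $w+\tau\theta\in\inte V$ for all small $\tau>0$. By Fatou's lemma and the second inequality in (\ref{semi}),
$$
\nu(A_l)+\nu\{x\in A_j:\ \bar w_l>\bar w_i\}\le1.
$$
The second term is therefore zero. Hence $\nu$-almost every $x\in A_j$ has $\bar w_l=\bar w_i$ for all $l\ne j$, which means that $x=\rho_{ij}$.

We have shown that $\beta(\{\rho\})\ge1$ for every root $\rho$. The function $x\mapsto\beta(\{x\})$ is the pointwise limit of $\chi(\cdot/r)*\beta$ as $r\to0$. It is thus positive-definite, with value $1$ at the origin and at the roots. By (\ref{subadd}), it equals $1$ on $L$. Hence $\beta\ge\delta_L$, and equality holds because $1_V*\beta=1=1_V*\delta_L$ a.e.
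\end{proof}

We now improve this convergence to the scale $\eps$.

\begin{lemma}\label{fine}
For every $t\in L$ and every $c>0$, we have $\beta_\eps(B(t,c\eps))\to1$.
\end{lemma}

\begin{proof}
We begin with a root $\rho$. Let $\rho'$ be a root with $\ip{\rho}{\rho'}_0=1$, so that $\rho-\rho'$ is a root with the same property. Let $q_\eps$ be the circumcenter of the triangle $0,\rho,\rho'$ for the inner product $\ip{\cdot}{\cdot}_\eps$. Then $q_\eps\to q_0=(\rho+\rho')/3$.

The points of $L$ nearest to $q_0$ are exactly $0$, $\rho$ and $\rho'$. Indeed, $|y|^2-2\ip{y}{q_0}_0\ge2-\frac43$ for any other root $y$, and the remaining lattice points satisfy $|y|\ge2>2|q_0|$. Also, $\ip{\rho}{t}_0<\ip{t}{t}_0$ for $t\in\T\setminus\{\rho\}$, and similarly for $\rho'$. We can therefore fix $0<r<\frac12$ so that, for all small $\eps$,
\begin{enumerate}[(i)]
\item $V_\eps+x$ misses $B(q_0,r)$ whenever $x$ is within distance $r$ of $L\setminus\{0,\rho,\rho'\}$;
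\item $B(0,r)\subset\inte(2V_\eps^-)$;
\item if $|h|<r$ and $\rho+h\notin\inte(2V_\eps^-)$, then $\ip{h}{\rho}_\eps\ge0$; the same holds for $\rho'$.
\end{enumerate}
In (iii), we have used that roots are not active.

Put $\ell(y)=\ip{y-q_\eps}{\rho}_\eps$ and $\ell'(y)=\ip{y-q_\eps}{\rho'}_\eps$. The inequalities defining $V_\eps$ for the roots $\rho$, $-\rho'$ and $\rho'-\rho$ give
$$
V_\eps\subset\{\ell\le0\},\qquad V_\eps+\rho'+h\subset\{\ell'\ge\ip{h}{\rho'}_\eps\},\qquad
V_\eps+\rho+h\subset\{\ell-\ell'\ge\ip{h}{\rho-\rho'}_\eps\}.
$$
Fix $a>0$, and consider the thin set
$$
R_\eps=\{y\in B(q_0,r):\ 0<\ell(y)<a\eps,\ \ -a\eps<\ell'(y)<0\}.
$$
Suppose that $x\in\supp\beta_\eps$ lies within distance $r$ of $L$ and that $V_\eps+x$ meets $R_\eps$. By (i)--(iii) and the three inclusions above, $x$ belongs to
$$
H_\eps=\{\rho+h:\ |h|<r,\ \ \ip{h}{\rho-\rho'}_\eps<2a\eps\}.
$$
By Lemma \ref{unique}, the points of a bounded set at distance at least $r$ from $L$ have $\beta_\eps$-measure $o(1)$. Hence
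$$
g_\eps*\beta_\eps\le\beta_\eps(H_\eps)+o(1)\quad\text{uniformly on }R_\eps.
$$
On the other hand, $|R_\eps|$ is at least a constant times $\eps^2$. By Lemma \ref{weak}, the average of $g_\eps*\beta_\eps$ over $R_\eps$ is thus $1+o(1)$. Since $\beta_\eps(B(\rho,r))\to1$, we obtain $\beta_\eps(B(\rho,r)\setminus H_\eps)\to0$.

We apply this, with a common $r$, to all the roots $\rho'$ with $\ip{\rho}{\rho'}_0=1$. Outside a set of $\beta_\eps$-measure $o(1)$, the points $\rho+h\in B(\rho,r)$ satisfy
$$
\ip{h}{\rho'}_\eps<2a\eps\quad\text{and}\quad\ip{h}{\rho'}_\eps=\ip{h}{\rho}_\eps-\ip{h}{\rho-\rho'}_\eps>-2a\eps
$$
for all such $\rho'$. These roots span $E$, so $|h|\le Ca\eps$, where $C$ depends only on $d$. As $a$ is arbitrary, the lemma holds for roots.

Finally, let $\psi_\eps=\chi(\cdot/(c\eps))*\beta_\eps$. For small $\eps$, we have $\psi_\eps(0)=1$. The case just proved, used with arbitrarily small constants, shows that $\psi_\eps(\rho)\to1$ for every root $\rho$. By (\ref{subadd}), $\psi_\eps(t)\to1$ for every $t\in L$. Since
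$$
\psi_\eps(t)\le\beta_\eps(B(t,c\eps))\le\beta_\eps(B(t,\tfrac12))\to1,
$$
the proof is complete.
\end{proof}

We can now show that the pattern, although it disappears from the limit body $P$, is remembered by the limit measure.

\begin{proposition}\label{rigid}
Under the assumption (\ref{hyp}), the limit $\gamma$ has the following properties.
\begin{enumerate}[(a)]
\item If $(x,s)\in\supp\gamma$ and $|s|<1$, then $x\in L$. If moreover $x\in\T$, then $s\notin C_x$.
\item If $(\xi,z)\in\supp\hat\gamma$, then $\xi\in L^*$ or $z\in\Z\setminus\{0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first assertion follows from $\beta=\delta_L$, and (b) follows from $\hat\beta=\delta_{L^*}$ and (\ref{marginal}). Let $J\subset C_t$ be compact, and let $c$ be given by Lemma \ref{geometry}(d). Then $\gamma_\eps$ vanishes on $B(t,c\eps)\times J$, so
$$
\min_{s\in J}\,(1-|s|)\;\gamma_\eps\big(B(t,\tfrac12)\times J\big)\le\beta_\eps\big(B(t,\tfrac12)\setminus B(t,c\eps)\big).
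$$
The right-hand side tends to $0$ by Lemmas \ref{unique} and \ref{fine}. Hence $\gamma$ vanishes on the open set $B(t,\frac12)\times C_t$.
\end{proof}

\section{Existence of polytopes with incomparable excesses}

Each of our two patterns is built from a homomorphism $\varphi$ of $L$ onto a finite abelian group. Put
$$
\T_0=\{t\in\T:\ \kappa(t)\ge2,\ \varphi(t)=0\}.
$$
In both cases, we choose one vector $t$ from each pair of opposite vectors in $\T_0$, and we set
\begin{equation}\label{lock}
C_t=(0,1),\qquad C_{-t}=(-1,0).
\end{equation}
The intervals that are not specified are empty. We write $e_i=1_{\{i\}}$.

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $d\ge6$, and define $\varphi:L\to\Z/2\Z$ by $\varphi(x)=x_1+\dots+x_6$. The set $\T_0$ contains the indicators of
$$
\{1,3\},\ \{3,5\},\ \{1,5\},\ \{1,4\},\ \{2,4\},\ \{4,6\},\quad\text{and}\quad\{2,4,l\}\ \text{ for }l>6.
$$
The six pairs are the edges of a connected graph on $\{1,\dots,6\}$ which contains a triangle. Their indicators thus generate the vectors of $\Z^6$ with even sum. Hence $\T_0$ generates $\ker\varphi$. We complete the pattern (\ref{lock}) by putting
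$$
t_1=1_{\{1,3,5\}},\quad C_{\pm t_1}=(-\tfrac13,\tfrac13),\qquad
t_2=1_{\{1,2,4\}},\quad C_{\pm t_2}=\pm(\tfrac13,\tfrac23).
$$
Note that $\varphi(t_1)=\varphi(t_2)=1$.

\medskip
\noindent{\it The upper bound for $\ttt$.} Let
$$
X=\big(\varphi^{-1}(0)\times\Z\big)\cup\big(\varphi^{-1}(1)\times(\Z+\tfrac13)\big).
$$
If $(y,s)\in X-X$, then $s\in\Z$ when $\varphi(y)=0$, and $s\in\Z\pm\frac13$ when $\varphi(y)=1$. By Lemma \ref{geometry}(c), the set $X-X$ meets $\inte(2K_\eps)$ only at the origin. Thus $K_\eps+X$ is a packing. Since $X$ has density $1$, we obtain $\ttt(K_\eps)\le1/|K_\eps|=1+O(\eps^3)$.

\medskip
\noindent{\it The lower bound for $\rr$.} Suppose that $\rr(K_\eps)-1=o(\eps^2)$ along a sequence $\eps\to0$. There are then tight measures $\sigma_\eps$ for $K_\eps$ whose supports have lower density at most $1+o(\eps^2)$. By Lemma \ref{auto}(b), they have autocorrelations $\alpha_\eps$ such that $\gamma_\eps=\hat\alpha_\eps$ satisfies (\ref{hyp}). We may assume that $\alpha_\eps\to\alpha$, so that $\gamma=\hat\alpha$ and $\hat\gamma=\alpha$. Let $\mu$ be given by Lemma \ref{select}. By Proposition \ref{rigid},
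\begin{enumerate}[(i)]
\item $\hat\mu=\delta_0$ on $\inte(2P)$, and $\hat\mu=0$ on a neighborhood of $\{t\}\times C_t$ for every $t\in\T$;
\item if $(\xi,z),(\xi',z')\in\supp\mu$, then $\xi-\xi'\in L^*$ or $z-z'\in\Z\setminus\{0\}$.
\end{enumerate}
These properties are preserved by translations of $\mu$, and $\mu\ne0$. We can thus assume that $0\in\supp\mu$.

The conditions $\xi-\xi'\in L^*$ and $z-z'\in\Z$ define two equivalence relations on $\supp\mu$, and every pair of points satisfies one of them. Hence one of the two relations holds for all pairs. If it is the first, then $\supp\mu\subset L^*\times\R$, and $\hat\mu$ is periodic under $L\times\{0\}$. It then has a point mass at $(t_1,0)$, contrary to (i).

The second relation therefore holds for all pairs. By (ii), there are vectors $v_n$, with $v_0=0$, such that $\mu$ is supported on
$$
\Lambda=\bigcup_{n\in\Z}\,(v_n+L^*)\times\{n\}.
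$$
Since $V_0$ tiles with $L$, the exponentials with frequencies in $\Lambda$ form an orthonormal basis of $L^2(P)$. By (i), $\int|\hat f|^2d\mu=\|f\|_2^2$ for $f\in C_c^\infty(\inte P)$, and hence for all $f\in L^2(P)$. Testing this identity on the basis functions, we get $\mu=\delta_\Lambda$. The Poisson summation formula now gives
$$
\hat\mu=\sum_{t\in L}\delta_t\otimes F_t,\qquad F_t(s)=\sum_{n\in\Z}a_t(n)\,e(-ns),\qquad a_t(n)=e(-v_n\cdot t).
$$
By (i), the periodic distribution $F_t$ vanishes on $C_t+\Z$ for $t\in\T$.

Recall that a distribution on $\R/\Z$ with finite support and bounded Fourier coefficients is a combination of point masses. If $t\in\T_0$, then $F_t$ is supported on $\Z$, so $a_t$ is constant and equal to $a_t(0)=1$. Since $a_{t+t'}=a_t\,a_{t'}$, we have $a_t=1$ for all $t\in\ker\varphi$. It follows that $a_{t_1}$ and $a_{t_2}$ are the same sequence $a$, and that $a(n)=\pm1$. The distribution $F_{t_1}=F_{t_2}$ vanishes on both $(-\frac13,\frac13)$ and $(\frac13,\frac23)$. Hence
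$$
a(n)=c_1\,e(n/3)+c_2\,e(-n/3)
$$
for some constants $c_1,c_2$, and so $a(0)+a(1)+a(2)=0$. This is impossible for three numbers equal to $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $d\ge17$, and consider the group
$$
G=\Big\{(g_0,\dots,g_5)\in(\Z/3\Z)^6:\ g_0=0,\ \sum_ng_n=0\Big\}\cong(\Z/3\Z)^4.
$$
We call $g\in G$ {\it balanced} if each residue occurs exactly twice among its entries. The rows of Tao's matrix
\begin{equation}\label{tao}
\begin{bmatrix}
0&0&0&0&0&0\\
0&0&1&1&2&2\\
0&1&0&2&2&1\\
0&1&2&0&1&2\\
0&2&2&1&0&1\\
0&2&1&2&1&0
\end{bmatrix}
\end{equation}
belong to $G$, and the difference of any two distinct rows is balanced.

Let $b_1,\dots,b_4$ be a basis of $G$. For $i\le16$, put $\varphi(e_i)=b_j$, where $j\equiv i\pmod4$. Put $\varphi(e_{17})=-(b_1+\dots+b_4)$, and $\varphi(e_i)=0$ for $i>17$. These values add up to $0$, so they define a homomorphism $\varphi$ of $L$ onto $G$.

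We check that $\T_0$ generates $\ker\varphi$. Any three of the indices $j,j+4,j+8,j+12$ form a set whose indicator is in $\T_0$. So does $\{2,6,10,l\}$ for $l>17$. Modulo the group generated by $\T_0$, we thus have $e_j=e_{j+4}=e_{j+8}=e_{j+12}$ and $3e_j=0$ for $1\le j\le4$, and $e_l=0$ for $l>17$. Since also $\sum_ie_i=0$, the quotient has at most $81$ elements, as required.

Moreover, every non-zero $g\in G$ equals $\varphi(t)$ for some $t\in\T$ with $\kappa(t)\ge2$. Indeed, a set with four elements has at least five subsets of any given cardinality modulo $3$. Hence at least $5^4$ subsets $S\subset\{1,\dots,16\}$ satisfy $\varphi(1_S)=g$, while only $136$ non-empty subsets are arcs.

We complete the pattern (\ref{lock}) by putting $C_t=(-\frac16,\frac16)$ whenever $\kappa(t)\ge2$ and $\varphi(t)$ is balanced.

\medskip
\noindent{\it The upper bound for $\rr$.} For $0\le n\le5$, choose $v_n$ such that $e(v_n\cdot x)=e(\varphi(x)_n/3)$ for $x\in L$. Let
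$$
\Lambda=\bigcup_{n=0}^5\,(v_n+L^*)\times(n+6\Z).
$$
This set has density $1$. By the Poisson summation formula, $\widehat{\delta_\Lambda}$ is a measure on $L\times\frac16\Z$, whose mass at $(t,j/6)$ is
$$
\frac16\sum_{n=0}^5e\Big(-\frac{\varphi(t)_n}{3}-\frac{jn}{6}\Big).
$$
This mass vanishes if $\varphi(t)=0$ and $j\notin6\Z$. It also vanishes if $\varphi(t)$ is balanced and $j=0$. By Lemma \ref{geometry}(c), $\widehat{\delta_\Lambda}=\delta_0$ on $\inte(2K_\eps)$. Testing against $f*\tilde f$ gives (\ref{tight}), with $\sigma=\delta_\Lambda$, for $f\in C_c^\infty(\inte K_\eps)$, and then for all $f\in L^2(K_\eps)$ by density. Hence $\rr(K_\eps)\le1/|K_\eps|=1+O(\eps^3)$.

\medskip
\noindent{\it The lower bound for $\ttt$.} Suppose that $\ttt(K_\eps)-1=o(\eps^2)$ along a sequence $\eps\to0$. There are then packings $K_\eps+X_\eps$ such that $\delta_{X_\eps}$ has a mean $m_\eps=1+o(\eps^2)$ and an autocorrelation $\alpha_\eps$. By Lemma \ref{auto}(a), $\gamma_\eps=\alpha_\eps/m_\eps$ satisfies (\ref{hyp}). We may assume that $\alpha_\eps\to\gamma$. Let $\mu$ be given by Lemma \ref{select}. By (\ref{parseval}),
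$$
\int|\widehat{1_P}|^2\,d\hat\gamma=\int1_P*1_P\,d\gamma=1=|\widehat{1_P}(0)|^2.
$$
Lemma \ref{select}(ii) thus applies to $1_P*\psi$ for every $\psi\in C_c^\infty$, and it shows that $\mu*1_P=1$ a.e.

By Fubini's theorem, there is a height $s_0$ such that the sets $V_0+x$, for $(x,s)\in\supp\mu$ with $|s-s_0|<\frac12$, cover almost all of $E$. By Lemma \ref{select}(i) and Proposition \ref{rigid}(a), these points $x$ lie in a single coset $x_0+L$. Since $V_0$ tiles with $L$, every point of the coset occurs. For each $x\in L$, choose $u(x)\in(-\frac12,\frac12)$ with $(x_0+x,\,s_0+u(x))\in\supp\mu$. Using Proposition \ref{rigid}(a) again, we get
\begin{equation}\label{avoid}
u(x+t)-u(x)\notin C_t,\quad x\in L,\ t\in\T.
\end{equation}

In particular, $u(x+t)\le u(x)$ for each of the vectors $t\in\T_0$ chosen in (\ref{lock}). Let $t^*$ be the sum of the chosen vectors. For each chosen $t$ and each $n\ge0$, we have
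$$
u(x+(n+1)t^*)\le u(x+t+nt^*)\le u(x+nt^*).
$$
The limit $U(x)=\lim_{n\to\infty}u(x+nt^*)$ therefore exists, lies in $[-\frac12,\frac12)$, and is invariant under $\ker\varphi$. It still satisfies (\ref{avoid}), because the intervals $C_t$ are open. We can thus regard $U$ as a function on $G$, and
$$
|U(g)-U(g')|\ge\tfrac16\quad\text{whenever }g-g'\text{ is balanced}.
$$
Divide $[-\frac12,\frac12)$ into six half-open intervals of length $\frac16$. Since $|G|=81$, the preimage $A$ of one of them has at least $14$ elements. No two elements of $A$ have a balanced difference, so the translates of $A$ by the six rows of (\ref{tao}) are disjoint. This gives $84\le81$, a contradiction.
\end{proof}

\begin{remark}\label{powers}
Let $k\ge2$ and $d\ge2k+20$. Then both parts of Theorem \ref{main} hold with $\eps^{2k-1}$ in place of $\eps^3$. To see this, we allow only vectors with $\kappa(t)\ge k$ to be active, and we restrict $\T_0$ accordingly. Put $Z=\{19,21,\dots,2k+19\}$. The set $Z$, the sets obtained from it by adding or removing one index $l\ge18$, and the sets $S\cup Z$ with $S\subset\{1,\dots,17\}$ all have at least $k$ arcs. The group generated by $\T_0$ thus contains $1_Z$ and every $e_l$ with $l\ge18$. Both proofs now apply when each set $S\subset\{1,\dots,17\}$ used in them is replaced by $S\cup Z$, and Lemma \ref{geometry}(b) gives the smaller error. Consequently, neither excess can be bounded by a constant times a positive power of the other with an exponent independent of the dimension.
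\end{remark}

\end{document}
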